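# Complete embedded minimal surfaces in ℝ³ with prescribed topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open surface, orientable or not, all of whose ends have infinite genus admits a complete bounded minimal embedding in ℝ³. This is the existence half of the embedded Calabi–Yau conjecture of Martín, Meeks, Nadirashvili, Pérez and Ros. The limit set can be chosen of Hausdorff dimension at most one. Every compact embedded minimal surface is approximated by such examples, with all new material placed near its boundary. We also prove a Mittag-Leffler-type theorem: planar ends can be added at any closed discrete set without creating self-intersections.

**Keywords.** Embedded minimal surface, Calabi–Yau problem, Mittag-Leffler theorem, desingularization, non-orientable surface.

**Mathematics Subject Classification (2020).** 53A10, 53C42, 32E30.

## 1. Introduction

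The Runge, Mergelyan and Mittag-Leffler theorems for minimal surfaces [1, 2] produce complete immersed examples in ℝ³ of every topological type. Alarcón and Vrhovnik [4] showed that ends of finite total curvature can be prescribed on any closed discrete subset of an open Riemann surface. Their surfaces are proper, and embedded in ℝⁿ for $n\ge5$ by general position.

In ℝ³ self-intersections are stable, and embedded surfaces obey strong restrictions. A complete embedded minimal surface of finite topology is proper, and so is every complete embedded annular end (Colding and Minicozzi [8]; see also [18]). A properly embedded minimal surface is orientable and has at most two limit ends [9]. This paper shows that such restrictions disappear for ends of infinite genus, once properness in ℝ³ is dropped.

### 1.1. The embedded Calabi–Yau conjecture

Nadirashvili [20] constructed a complete bounded minimal disc, and Ferrer, Martín and Meeks [10] realized arbitrary topology by immersed examples. The embedded Calabi–Yau conjecture of Martín, Meeks, Nadirashvili, Pérez and Ros (see [10, 17]) predicts that a connected open surface has a complete bounded minimal *embedding* in ℝ³ exactly when all its ends have infinite genus. It also predicts that such a surface, even a non-orientable one, embeds completely and properly in some bounded domain.

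Non-proper complete embedded minimal hypersurfaces were recently found in $\mathbb R^{n+1}$ for $n\ge3$ [5]. In ℝ³ we know of no published complete embedded example that is non-proper or non-orientable; see [6] for a recent account. Our first result gives both existence statements in full.

**Theorem 1.1.** *Let $M$ be a connected open surface, orientable or not, all of whose ends have infinite genus. Then there is a complete minimal embedding $X:M\to\mathbb R^3$ with bounded image and the following properties.*

1. *The limit set $Z$ of $X$ is disjoint from $X(M)$ and has Hausdorff dimension at most one. In particular, $X$ is a proper embedding into the bounded domain $B\setminus Z$, for a large ball $B$.*
2. *Distinct ends have disjoint limit sets.*

*Furthermore, let $K\subset M$ be a compact connected smooth domain such that each component of $M\setminus\mathring K$ is noncompact and has connected boundary. Let $X_0$ be a minimal embedding of a neighbourhood of $K$, and let $\delta>0$. Then $X$ can be chosen arbitrarily close to $X_0$ on $K$, with $X(M\setminus K)$ in the $\delta$-neighbourhood of $X_0(bK)$.*

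**Corollary 1.2.** *A connected open surface with at most countably many ends admits a complete bounded minimal embedding in ℝ³ if and only if every end has infinite genus.*

*Proof.* The ends of finite genus form an open subset of a countable compact space. If this subset is nonempty, it contains an isolated point. That end is annular, hence proper by [8, 18]. The converse is Theorem 1.1. ∎

We do not prove the necessity half of the conjecture for uncountably many ends. Nor do we treat the variants in which a smooth domain is prescribed.

### 1.2. A Mittag-Leffler theorem for embedded surfaces

A *planar end* is an embedded end of finite total curvature asymptotic to a plane.

**Theorem 1.3.** *Let $M$ be as in Theorem 1.1, and let $E\subset M$ be closed and discrete. Then there is a complete injective minimal immersion $M\setminus E\to\mathbb R^3$ with a horizontal planar end at every point of $E$.*

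This is a counterpart in ℝ³ of [4, Corollary 1.2(ii)], with control of the topology but not of the conformal structure. Filling in the annular ends of a given surface, we obtain the following.

**Corollary 1.4.** *Every connected open surface of infinite genus whose ends of finite genus are all isolated admits a complete injective minimal immersion in ℝ³.*

### 1.3. Method of proof

The main step, Theorem 6.1, extends an embedded surface by a large intrinsic distance inside a thin tube around its boundary. The difficulty is that sheets added to lengthen paths tend to wrap around the boundary and meet the surface again, which creates shortcuts. We guide them along a long mean convex double spiral that touches the surface only at its boundary. A path must then either follow the spiral or cross many layers of sheets nearly tangent to it.

The length estimate for these layers is Nadirashvili's Pythagorean argument [20], in the extrinsic form used for complex curves and hypersurfaces in [3, 11]. Controlling topology by attaching bands follows [10], and small limit sets for immersed surfaces go back to [16].

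Two analytic tools turn the sheets while keeping them embedded.

- The first replaces a double curve by a Scherk tower. This method is due to Kapouleas [12], who announced a general theorem without symmetry in [13]. We prove the version we need, using the partition idea of Montiel and Ros [19] in the linear estimate.
- The second trades mean curvature for many small catenoidal necks, as in doubling constructions [13]. We obtain it by prescribing poles in the spinor representation [14].

### Organization of the paper

Section 2 fixes notation. Sections 3 and 4 contain the two analytic tools. Section 5 combines them to cut an embedded surface along a minimal disc. Section 6 proves the main theorems.

## 2. Notation and preliminaries

### 2.1. Pieces

A *piece* consists of the following data:

- a compact surface $M$, possibly disconnected or non-orientable, each of whose components has nonempty boundary;
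- a finite set $E\subset\mathring M$;
- a minimal immersion $X$ of $M\setminus E$, defined on a slightly larger surface, which near each point of $E$ is a graph $x_3=v(\xi)$, where $\xi=1/(x_1+ix_2)$ and $v$ is smooth at $0$.

We write $X:M\to\mathbb R^3$. The piece is *embedded* if $X$ is injective and the heights $v(0)$ of its ends are distinct. Approximation is in $C^1$, and near $E$ it refers to the functions $v$. Embeddedness is an open condition. For Theorem 1.1 one may take $E=\varnothing$ throughout.

Near $E$, the area of a graph minus the area of its projection has the smooth integrand $|\xi|^{-4}\big((1+|\xi|^4|\nabla v|^2)^{1/2}-1\big)$. There we always use this renormalized area, vertical displacements, and the area form of the $\xi$-disc. With this convention the minimal surface equation is a smooth elliptic variational equation on the compact surface $M$.

Let $H$ be the mean curvature and $L=\Delta+|A|^2$ the Jacobi operator. Put $Q(u,v)=\int\langle\nabla u,\nabla v\rangle-|A|^2uv$. These act on normal fields, which we write as functions wherever a unit normal $N$ is chosen.

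The operator $L$ has the unique continuation property and $\mathring M$ has no compact component. Hence $L$ maps $C^\infty(\mathring M)$ onto itself [15]. Dirichlet eigenvalues decrease strictly as the domain grows. So $\mathring M$ is exhausted by *nondegenerate* domains, on which the Dirichlet problem for $L$ is invertible.

**Lemma 2.1.** *Let $F$ be a compact set of pairs of distinct points of $\mathring M\setminus E$. On compact subsets of $\mathring M$, a piece can be approximated by pieces whose two sheets are transverse at every pair in $F$ with the same image.*

*Proof.* Work on a nondegenerate domain. For $p\ne q$ there is a Jacobi field with $u(p)\neq0=u(q)$. Otherwise a combination $G_p-cG_q$ of Green functions would have zero Cauchy data, contradicting unique continuation.

By the implicit function theorem, any finitely many Jacobi fields are the velocities of a family $X_t$ of pieces. By compactness we can choose the family so that $(p,q,t)\mapsto X_t(p)-X_t(q)$ is transverse to $0$ near $F\times\{0\}$. Apply Sard's theorem. ∎

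### 2.2. Spinors

For $a\in\mathbb C^2$ put
$$\Phi(a)=\tfrac12\big(a_1^2-a_2^2,\ i(a_1^2+a_2^2),\ 2a_1a_2\big),\qquad Ja=(-\bar a_2,\bar a_1).$$
Let $\Phi(a,b)$ be the associated symmetric bilinear map. The group $\mathbb R_+SU(2)$ acts simply transitively on $\mathbb C^2\setminus\{0\}$, commutes with $J$, and induces rotations and dilations of $\Phi$. Checking at $a=(1,0)$ shows that, for $a\ne0$, both $\operatorname{Re}\Phi(a,\cdot)$ and $\operatorname{Im}\Phi(a,\cdot)$ map onto ℝ³, and
$$\Phi(a,b)\in\mathbb R^3\iff b\in\mathbb R\,Ja,\qquad 2\Phi(a,Ja)=|a|^2\nu(a).\tag{2.1}$$
Here $\nu(a)$ is a unit normal to the plane spanned by $\operatorname{Re}\Phi(a)$ and $\operatorname{Im}\Phi(a)$.

In a conformal coordinate $w$, a conformal immersion of class $C^{1,1}$ satisfies $\partial X/\partial w=\Phi(\psi)$ for a nowhere vanishing *spinor* $\psi$. Since $\Delta X$ is real, (2.1) gives a real function $U$ with
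$$\mathcal D\psi:=\bar\partial\psi-\pi UJ\psi=0,\qquad \Delta_wX=4\pi U|\psi|^2\nu(\psi).\tag{2.2}$$

Spinors transform by the factor $(dw/dw')^{1/2}$ under holomorphic changes of coordinate, and by $iJ$ under $w\mapsto\bar w$. With signs fixed by $\psi$, these rules define a real vector bundle $\mathcal E$ of rank four, carrying the operators $\bar\partial$ and $\mathcal D$. No orientation is needed.

A nowhere vanishing holomorphic section $\tilde\psi$ with zero real periods gives the minimal immersion $2\operatorname{Re}\int\Phi(\tilde\psi)\,dw$. At a planar end the spinor has a simple pole. Adding a holomorphic section that vanishes there changes the immersion by a map harmonic at the puncture, so the end stays horizontal and planar. We write $\mathcal E(-E)$ for $\mathcal E$ twisted by simple zeros on $E$.

**Lemma 2.2.** *Let $S$ be a compact Lipschitz domain, each component having nonempty boundary. Let $C_1,\dots,C_b$ be a homology basis carried by a spine of $S$, and let $E$ be a finite set off the spine near which $U=0$. Then*
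$$e\longmapsto\Big(\mathcal De,\ \Big(\operatorname{Re}\oint_{C_m}\Phi(\psi,e)\,dw\Big)_m\Big)$$
*maps $W^{1,8}(S,\mathcal E(-E))$ onto $L^8\times\mathbb R^{3b}$. In particular it has a bounded right inverse.*

*Proof.* Local Cauchy transforms invert $\mathcal D$ on the right up to a compact operator, so the range is closed. Let $(v,\lambda)$ annihilate the range, and extend $v\in L^{8/7}$ by zero outside $S$.

Off the spine, $v$ solves the adjoint equation, a Cauchy–Riemann system with bounded zeroth order term. Every component of the complement of the spine reaches $bS$, so $v=0$ by Carleman's unique continuation theorem. Then $\lambda=0$, because $\operatorname{Re}\Phi(\psi,\cdot)$ is pointwise surjective. ∎

The next lemma is a standard form of Mergelyan approximation; compare [1, Chapter 3].

**Lemma 2.3.** *Let $X:M\to\mathbb R^3$ be an embedded piece. Let $X^+$ be a smooth embedding that extends $X$ over a band attached to $bM$, with core arc $\alpha$. Then $X^+$ can be approximated in $C^1$ along $M\cup\alpha$ by minimal embeddings of neighbourhoods of $M\cup\alpha$.*

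*Proof.* Use the conformal structure and the spinor $\psi$ of $X^+$. The spinor is holomorphic on $M\setminus E$. By the Mergelyan–Bishop theorem [7], it is a uniform limit on $M\cup\alpha$ of meromorphic sections $\tilde\psi$ on a neighbourhood, with $\tilde\psi-\psi$ vanishing on $E$. In the non-orientable case, approximate on the double cover and average.

Consider the real periods of the curves in $M$, together with the integral along $\alpha$. Their differential is an isomorphism on a finite-dimensional space of continuous sections that are holomorphic on $M$ and vanish on $E$. For the curves in $M$ this follows from Lemma 2.2, and for $\alpha$ we use sections supported on the arc. Approximate these sections too, and restore the periods by the implicit function theorem.

The resulting immersion is injective on $M\cup\alpha$, hence near it. ∎

## 3. Desingularizing a double curve

**Theorem 3.1.** *Let $X:M\to\mathbb R^3$ be a piece. Let $\gamma\subset\mathbb R^3$ be a simple closed curve or a compact arc. Suppose that $\gamma$ is the diffeomorphic image of two disjoint two-sided curves $\gamma^1,\gamma^2\subset M\setminus E$, along which the two sheets cross transversely. Closed curves are to lie in $\mathring M$, and arcs are to meet $bM$ transversely and exactly at their endpoints. Let $W$ be a thin tubular neighbourhood of $\gamma^1\cup\gamma^2$.*

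*After removing an arbitrarily thin collar of $bM$, there is a sequence of pieces $X_\nu$ whose domains are obtained from $M$ by replacing $W$ with a connected surface $W_\nu$, such that:*

- *$X_\nu\to X$ on $M\setminus W$;*
- *$X_\nu$ embeds $W_\nu$;*
- *$X_\nu(W_\nu)\to X(W)$ in Hausdorff distance, and smoothly away from $\gamma$.*

### 3.1. Scherk's surfaces

We use the following classical facts; see [12, §2]. Let $e_1,e_2$ be unit vectors at an angle $\theta\in(0,\pi)$, both orthogonal to a unit vector $T$, and let $\lambda>0$.

Scherk's singly periodic minimal surface with these data is embedded and has period $2\pi\lambda T$. Its four ends are exponentially asymptotic to half-planes parallel to $T$ and to $e_1$, $e_2$, $e_3=-e_1$, $e_4=-e_2$. It is centrally symmetric. It is also symmetric in a family of planes orthogonal to $T$ and spaced $\pi\lambda$ apart.

The Gauss map identifies the quotient $\mathcal S$ by the period conformally with $S^2$ minus four points of the equator $T^\perp$. It maps each half period between consecutive symmetry planes onto a hemisphere. Under it, $Q(v,v)$ becomes $\int_{S^2}|\nabla v|^2-2v^2$, whose kernel is spanned by the components of $N$.

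We parametrize these surfaces, smoothly in their data, by
$$q\mapsto\lambda z(q)T+\sigma(q),\qquad q\in\mathcal S,$$
with a fixed function $z:\mathcal S\to\mathbb R/2\pi\mathbb Z$. We arrange three things.

- The symmetry planes correspond to $z\in\pi\mathbb Z$.
- $\langle\sigma,T\rangle$ vanishes near these planes and on the ends.
- The ends have coordinates $(t,z)$, $t\ge1$, in which $\sigma=te_i+\text{const}+O(e^{-ct})$.

Extend $t\ge0$ smoothly to $\mathcal S$. Let $\chi(t)$ be a cutoff equal to $0$ for $t\le1$ and to $1$ for $t\ge2$.

### 3.2. Approximate solutions

Let $s$ be arclength on $\gamma$, and $T=\gamma'$. Cutting $\mathring M$ along $\gamma^1\cup\gamma^2$ gives a surface $M^c$ with four collars, called *wings*. They have coordinates $(s,x)$, $0\le x\le2x_0$, with $X(s,0)=\gamma(s)$ and $\partial_xX(s,0)=e_i(s)$ a unit vector orthogonal to $T$. For an arc, all estimates below are locally uniform over $\mathring M$.

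Given a small $\varepsilon>0$, a positive smooth function $\lambda(s,\varepsilon)$ and a *phase* $\varphi\in\mathbb R/2\pi\mathbb Z$, put
$$S_\varphi=\Big\{(s,q)\in\gamma\times\mathcal S:\ z(q)=\varphi+\varepsilon^{-1}\int_0^s\frac{ds}{\lambda}\Big\}.$$
Glue its ends to the wings of $M^c$ by $x=\varepsilon t$. If $\gamma$ is closed, we use only those $\varepsilon$ for which $\oint ds/\lambda\in2\pi\varepsilon\mathbb Z$; they accumulate at $0$. A vector field $V$ on $\mathcal S$ lifts to $S_\varphi$ as $D_V=V+\varepsilon\lambda\,dz(V)\,\partial_s$. On the ends we take $V=\partial_t$ or $V=\partial_z$.

Call a function *admissible* if it has the form $\chi f^o+f^i$, where:

- the *outer part* $f^o$ is smooth on $M^c\times[0,\varepsilon_0)$;
- the *inner part* $f^i$ is smooth in $(s,q,\varepsilon)$, and decays with all its derivatives faster than any power of $t$.

Inner parts are cut off in $x_0/2\le x\le x_0$, which causes only errors $O(\varepsilon^\infty)$. Admissibility is preserved by products, by composition with smooth functions, and by $D_V$.

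We consider the maps
$$X_\varepsilon=\chi X+(1-\chi)\gamma(s)+\varepsilon Y,\qquad Y\text{ admissible}.$$
We require that for each $s$ the *cell* $q\mapsto\lambda zT+\chi te_i+Y|_{\varepsilon=0}$ be a translate of the parametrized Scherk surface with the data at $s$.

Then $\varepsilon^{-1}D_VX_\varepsilon$, $N$, $\varepsilon A$ and $\varepsilon H$ are admissible. At $\varepsilon=0$ and fixed $q$ they reduce to the corresponding quantities of the cell. Their outer parts are computed from the immersion $X+\varepsilon Y^o$ of $M^c$.

The normal velocity of the family $\varphi\mapsto S_\varphi$ is $-\varepsilon\Theta$, where
$$\Theta=\lambda\langle\partial_sX_\varepsilon,N\rangle .$$
The function $\Theta$ has no outer part, and it equals $\lambda\langle T,N\rangle$ at $\varepsilon=0$.

**Lemma 3.2.** *For every $k$ one can choose $\lambda$ and $Y$ so that $H=O(\varepsilon^k)$, together with all its derivatives $D_V$ and $\partial_s$. Consequently $L\Theta=O(\varepsilon^{k-1})$.*

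*Proof.* **A conservation law.** On $\gamma\times\mathcal S$ consider the 2-form $\omega=\frac12\langle N,dX_\varepsilon\times dX_\varepsilon\rangle$. Evaluating on two principal directions and a transverse vector gives $d\omega=\pm H\,X_\varepsilon^*(dx_1\wedge dx_2\wedge dx_3)$. Put $\mathcal T(s,\varepsilon)=\varepsilon^{-2}\int_{\{s\}\times\mathcal S}\omega$. Stokes' theorem gives
$$\partial_s\mathcal T=\pm\lambda^{-1}\int_{\mathcal S}H\Theta\,d\mu,\tag{3.1}$$
where $d\mu$ is the area element divided by $\varepsilon^2$.

Let $h$ be the height of the cell in the direction $T$; it is harmonic. At $\varepsilon=0$ the integrand of $\mathcal T$ is
$$dA-\lambda\,dz\wedge *dh=\langle N,T\rangle^2dA+d\big((h-\lambda z)*dh\big).$$
Hence $\mathcal T(s,0)=\lambda^2m(\theta(s))$ for a smooth function $m>0$.

We prove by induction that we can achieve
$$H=\varepsilon^{k-1}f^i+\varepsilon^k\chi f^o,\qquad\partial_s\mathcal T=O(\varepsilon^k).\tag{$I_k$}$$
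For $k=1$, take $\lambda=m(\theta)^{-1/2}$ and any $Y$ with the required cells. Now assume $(I_k)$, and denote by $f^i,f^o$ also their values at $\varepsilon=0$. By (3.1),
$$\int_{\mathcal S}f^i\langle N,T\rangle\,dA=0\quad\text{for all }s.\tag{3.2}$$

**Correcting $H$.** Let $Z$ be a smooth vector field along $M^c$ with the same boundary value $a(s)$ on all four wings. Put $b_i=\partial_xZ|_{x=0}$ on the $i$-th wing, and let $\zeta$ be the normal part of $Z$. Let $v$ be an admissible function and $N^0$ the normal of the cell. Add to $X_\varepsilon$ the term
$$\varepsilon^k\big(\chi Z+(1-\chi)a\big)+\varepsilon^{k+1}vN^0 .$$
To leading order, this replaces $f^o$ by $f^o+L\zeta$, and it replaces $f^i$ by
$$f^i+L_s\big(\langle\lambda za'+\chi tb_i,N^0\rangle+v\big).$$
Here $L_s$ is the Jacobi operator of the cell.

Consider the equation $L_sv=F$ with $F$ rapidly decreasing. It has a solution of finite energy exactly when $\int FN^0=0$, as one sees on $S^2$. On each end this solution is a constant plus a rapidly decreasing function. It can be chosen smooth in $s$.

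The term with $a'$ contributes nothing to $\int FN^0$. Indeed, replacing $\lambda z$ by $h$ changes it by $L_s$ of a compactly supported function, and $L_s(h\langle a',N^0\rangle)=2\langle dN^0(T),a'\rangle$. Moreover, central symmetry gives
$$\int_{\mathcal S}N^0\otimes dN^0\,dA=0.\tag{3.3}$$

By Green's formula, the term with $b_i$ contributes
$$2\pi\lambda\big(\langle b_1+b_3,n_1\rangle n_1+\langle b_2+b_4,n_2\rangle n_2\big),$$
where $n_1,n_2$ are the normals of the two sheets. The two coefficients are the jumps of the normal derivative of $\zeta$ across $\gamma^1$ and $\gamma^2$. Since $n_1,n_2$ span $T^\perp$, (3.2) shows that these jumps can be chosen to cancel $\int f^iN^0$.

We therefore need a continuous, piecewise smooth $\zeta$ with $L\zeta=-f^o$ and the chosen jumps. The equation determines the jumps of all higher derivatives. Borel's lemma provides a function having these jumps, and the remaining smooth error is removed by the surjectivity of $L$.

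Define $a\perp T$ by requiring its normal components on the two sheets to be the values of $\zeta$. Add a tangential field to $\zeta$ to obtain $Z$, and then solve for $v$. This gives the first half of $(I_{k+1})$, and it changes $\mathcal T$ by $O(\varepsilon^k)$.

**Correcting $\mathcal T$.** Replace $\lambda$ by $\lambda+\varepsilon^k\beta(s)$, and $Y$ by $Y+\varepsilon^k\beta\,\partial_\lambda\sigma$. The cells are minimal for every $\lambda$, and the outer immersion changes by $O(\varepsilon^{k+1})$. So the first half of $(I_{k+1})$ persists. The coefficient of $\varepsilon^k$ in $\mathcal T$ changes by $2\lambda m\beta$, and we choose $\beta$ to make it vanish. This proves $(I_{k+1})$.

The last assertion of the lemma follows by differentiating $H$ in $\varphi$. ∎

### 3.3. The linear estimate

Fix a large $k$ and a compact smooth domain $M'\subset\mathring M$. If $\gamma$ is closed, take $M'$ nondegenerate and containing $\overline W$ in its interior. Let $S$ be the part of $S_\varphi$ lying over $M'$.

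**Lemma 3.3.** *For small $\varepsilon$ and all $\varphi$ we have $\|u\|_{L^2}\le C\|Lu\|_{L^2}$ in each of the following cases:*

- *$\gamma$ is an arc, and $u$ is smooth and compactly supported in the interior of $S$;*
- *$\gamma$ is closed, $u\in H^2\cap H^1_0(S)$, and $u\perp\Theta$.*

*Proof.* We write $Q(u)=Q(u,u)$.

**Step 1: One half period.** Lift $z$ to ℝ and put $D_j=\{j\pi\le z\le(j+1)\pi,\ x\le x_0\}$. There are $O(1/\varepsilon)$ such sets. For an arc we include a margin of them on which $u=0$.

After rescaling by $1/\varepsilon$, identify $D_j$ with part of a half period of the cell at one of its values $s=s_j$. Let $N_j$ be the normal of that cell. The two metrics differ by $O(\varepsilon(1+t))$, and the two potentials $|A|^2$ differ by $O(\varepsilon(1+t)^{-6}+\varepsilon^2)$. In the rescaled metric put
$$\|v\|_j^2=\int_{D_j}|\nabla v|^2+(1+t)^{-4}v^2 .$$
Hardy's inequality gives $\int_{D_j}(1+t)^{-2}v^2\le C\|v\|_j^2$.

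The Neumann eigenvalues of a hemisphere are $0,2,2,6,\dots$. The eigenvalue $2$ belongs to the components of $N^\perp$, the part of $N$ orthogonal to $T$. Choose a rotationally symmetric weight, compactly supported in the open hemisphere and close to $1$ in $L^2$. Let $\mu_j(v)$ be the integral of $v$ against this weight, through the Gauss map $N_j$.

If the weight is close enough to $1$, the spherical form is positive definite on the functions with $\mu_j(v)=0$ and $\mu_j(vN_j^\perp)=0$. For $x_0$ small, and then $\varepsilon$ small, it follows that
$$Q_{D_j}(v)\ge c\|v\|_j^2\quad\text{whenever }\mu_j(v)=0\text{ and }\mu_j(vN_j^\perp)=0.\tag{3.4}$$
To see this, take a normalized violating sequence. By Hardy's inequality, $\varepsilon^2\int v^2\le Cx_0^2$, and the decaying potential terms pass to a weak limit. That limit has $Q\le0$ on the hemisphere, so it vanishes. Then the gradients tend to zero, which contradicts the normalization.

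For $a\perp T(s_j)$, the function $\langle a,N_j\rangle$ is a Jacobi field of the cell and satisfies the Neumann condition. The comparison above therefore gives
$$|Q_{D_j}(\langle a,N_j\rangle,v)|\le C\varepsilon^{1/2}|a|\,\|v\|_j,\qquad|Q_{D_j}(\langle a,N_j\rangle)|\le C\varepsilon|a|^2.\tag{3.5}$$

**Step 2: The negative part.** Put $\kappa_j=\mu_j(u)/\mu_j(\Theta)$; the denominators are bounded away from zero. In the closed case, subtract a multiple of $\Theta$ from $u$ to make $\kappa_0=0$. This does not decrease $\|u\|_{L^2}$, and it changes $Lu$ by $O(\varepsilon^{k-2})\|u\|_{L^2}$. In both cases
$$\max_j|\kappa_j|^2\le C\varepsilon^{-1}\sum_j|\kappa_j-\kappa_{j-1}|^2.$$

Choose layers around the curves $z=j\pi$ that miss the supports of the weights. On the $j$-th layer let $g_j(z)$ increase from $0$ to $1$, and let $B_j$ be a compactly supported bump function. Let $\kappa$ equal $\kappa_{j-1}+(\kappa_j-\kappa_{j-1})g_j$ on that layer, and $\kappa_j$ on the rest of $D_j$. Put
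$$u_-=\kappa\Theta+\sum_j(\kappa_j-\kappa_{j-1})B_j .$$
Since $L\Theta=O(\varepsilon^{k-1})$, up to a negligible error we have $Q(u_-)=\sum_jq_j|\kappa_j-\kappa_{j-1}|^2$, where
$$q_j=\int|\nabla g_j|^2\Theta^2+2Q(g_j\Theta,B_j)+Q(B_j).$$

On the cell, $\Theta$ vanishes on $z=j\pi$ and has nonzero normal derivative there. Let the transition of $g_j$ become sharp. Then the first term tends to zero, and the second tends to $2\int_{z=j\pi}B_j\,\partial_\nu\Theta$. So take $B_j$ to be a small multiple, of the right sign, of a fixed bump, and then fix a sufficiently sharp $g_j$. For small $\varepsilon$ we get $q_j\le-c$ uniformly, and hence
$$Q(u_-)\le-c\sum_j|\kappa_j-\kappa_{j-1}|^2.\tag{3.6}$$

**Step 3: The positive part.** The function $u_+=u-u_-$ satisfies $\mu_j(u_+)=0$. On $D_j$ write $u_+=\langle a_j,N_j\rangle+v_j$, with $a_j\perp T(s_j)$ and $v_j$ as in (3.4). Put
$$\mathsf E=\sum_j\big(\|v_j\|_j^2+\varepsilon|a_j|^2+|\kappa_j-\kappa_{j-1}|^2\big)+\|u_+\|^2_{H^1(S\setminus\bigcup D_j)} .$$
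Let $S^\delta$ be $S$ with the region $x<\delta$ removed. Hardy's inequality and the bound on $\max|\kappa_j|$ give
$$\|u_\pm\|_{L^2}^2\le C\mathsf E,\qquad\|u_+\|^2_{L^2(S\setminus S^\delta)}\le C\delta\,\mathsf E,\qquad\|u_-\|_{L^1}\le C(\varepsilon\mathsf E)^{1/2}.\tag{3.7}$$
Comparing the traces of $u_+$ from the two sides of a compact arc of $z=j\pi$ gives
$$|a_j-a_{j-1}|\le C\big(\|v_j\|_j+\|v_{j-1}\|_{j-1}+\varepsilon|a_j|\big).\tag{3.8}$$
Averaging over $\delta\le x\le2\delta$ on the wings, where $N_j$ is close to $\pm n_1$ or $\pm n_2$, gives
$$\varepsilon\sum_j|a_j|^2\le C\delta\sum_j\|v_j\|_j^2+C_\delta\|u_+\|^2_{L^2(S^\delta)}.$$
Combining this with (3.4)–(3.7), for a fixed small $\delta_0$, we obtain
$$Q(u,u_+-u_-)=Q(u_+)-Q(u_-)\ge c\,\mathsf E-C\|u_+\|^2_{L^2(S^{\delta_0})}.\tag{3.9}$$

**Step 4: Conclusion.** If the lemma fails, there is a sequence with $\varepsilon\to0$, $\mathsf E=1$ and $\|Lu\|_{L^2}\to0$. The left side of (3.9) then tends to zero. By Rellich's theorem, a subsequence of $u_+$ converges in $L^2(S^\delta)$, for every $\delta$, to some $u_\infty\in L^2(M')$. By (3.9), $u_\infty\neq0$.

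Let $\zeta$ be a smooth normal field on $M'$, vanishing on $bM'$ in the closed case. By transversality, near $\gamma^1\cup\gamma^2$ it is the normal part of a single ambient vector field $Z$. On $S$, use $\tilde\zeta=\langle Z,N\rangle$ near $\gamma$, patched to $\zeta$ elsewhere.

Away from $\gamma$ we have $L\tilde\zeta\to L\zeta$. Near $\gamma$,
$$L\tilde\zeta=2\langle\nabla Z,\nabla N\rangle+O(1)=\varepsilon^{-1}f(s,q)+O(1).$$
Here $f$ is rapidly decreasing and linear in $dN^0$, so $\int_{\mathcal S}fN^0=0$ by (3.3).

On $D_j\cup D_{j+1}$, the function $u$ equals $\langle a_j+\lambda\kappa_jT,N_j\rangle$ up to errors controlled by $v_j$, $v_{j+1}$, (3.8), and the neighbouring differences of $\kappa$. Therefore
$$\Big|\int_S\varepsilon^{-1}fu\Big|\le C\varepsilon\sum_j\big(\|v_j\|_j+|\kappa_j-\kappa_{j-1}|+\varepsilon|a_j|+\varepsilon|\kappa_j|\big)\le C\varepsilon^{1/2}.$$
By (3.7), the bounded term contributes arbitrarily little near $\gamma$. Passing to the limit in $\int uL\tilde\zeta=\int\tilde\zeta Lu$ gives $\int u_\infty L\zeta=0$.

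In the closed case, nondegeneracy forces $u_\infty=0$. In the arc case, $u_\infty$ extended by zero is a compactly supported Jacobi field, so it also vanishes. This is a contradiction. ∎

### 3.4. Proof of Theorem 3.1

The mean curvature of the normal graph of $u$ is $H+Lu+\mathcal N(u)$. The surfaces have bounded geometry at scale $\varepsilon$. So the Schauder estimates, and the quadratic estimate for $\mathcal N$, lose only a fixed power of $\varepsilon$, independent of $k$. We take $k$ much larger than this power.

Suppose that $\gamma$ is an arc. By duality, Lemma 3.3 gives a right inverse $G$ of $L$ that is bounded on $L^2(S)$. Let $\chi_0$ be a cutoff supported in the interior of $S$. The contraction principle solves $u=-G\big(\chi_0(H+\mathcal N(u))\big)$, with $u=O(\varepsilon^{k/2})$ in $C^{2,\alpha}$ on the support of $\chi_0$. The graph is minimal where $\chi_0=1$.

Suppose that $\gamma$ is closed. Since $L\Theta=O(\varepsilon^{k-1})$, Lemma 3.3 shows that the self-adjoint compression of $L$ to $\Theta^\perp$ is uniformly invertible. For each $\varphi$ we obtain a unique small $u\perp\Theta$, zero on $bS$, whose graph has mean curvature $c(\varphi)\Theta$. It is smooth in $\varphi$. Differentiating its equation shows that $\partial_\varphi u$ is also of high order in $\varepsilon$.

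These graphs have a common boundary, and their area is a periodic function of $\varphi$. At a critical point of this function, the first variation formula gives
$$c(\varphi)\int\Theta\,\big(\varepsilon\Theta+O(\varepsilon^{k/4})\big)=0 .$$
Since $\int\Theta^2\asymp\varepsilon$, we get $c(\varphi)=0$. So that graph is minimal.

In both cases, at scale $\varepsilon$ near $\gamma$ the surfaces converge smoothly to embedded Scherk surfaces. For large $t$ they consist of four graphs over the wings, of height $O(\varepsilon)$ and small slope. So they are embedded near $\gamma$ and converge as claimed. ∎

## 4. Replacing mean curvature by necks

Let $X:S\to\mathbb R^3$ be a $C^1$ immersion, made of real analytic parts glued along analytic curves. Assume that it satisfies the definition of a piece except on a compact set $\mathcal U$. This set is a finite disjoint union of annuli and rectangles, on which $X$ is injective and $H\ne0$. Assume also that $S$ has a spine avoiding $\mathcal U$. For $p\in\mathcal U$, let $n(p)$ be the unit normal opposite to the mean curvature vector.

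Let $G_p$, $p\in\mathcal U$, be a continuous family of compact embedded minimal annuli. Each is parametrized by a planar domain on which its spinor is single-valued. Assume that $G_p$ is tangent to $X$ at $X(p)$, at an interior point, and that the following holds.

**(G)** $G_p\cap X(\mathcal U)=\{X(p)\}$. Moreover, the signed distance $\delta_p$ to $G_p$, positive towards $n(p)$, satisfies $\delta_p(X(q))\le-c\operatorname{dist}(p,q)^2$ for $q\in\mathcal U$ near $p$, uniformly in $p$.

**Proposition 4.1.** *There is a sequence of pieces $\tilde X$ with domains $S_0\cup A_1\cup\dots\cup A_N$, where $N$ varies. Here $S_0$ is $S$ minus small discs around points $p_j\in\mathcal U$, and $A_j$ is a planar surface attached along the boundary $c_j$ of the $j$-th disc. Along the sequence:*

1. *$\tilde X-X\to0$ uniformly on $S_0$, and smoothly away from $\mathcal U$. Uniformly in $j$, $\tilde X(A_j)$ approaches $G_{p_j}$, and its free boundary approaches $bG_{p_j}$.*
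2. *$\tilde X$ embeds each $A_j$. It also embeds $S_0\cap S'$, for any given compact domain $S'\supset\mathcal U$ embedded by $X$.*
3. *$\tilde X(A_j)\cap\tilde X(c_i)=\varnothing$ for $i\ne j$.*

*Proof.* Analytic welding gives conformal charts across the seams that are analytic on each closed side. Hence the spinor $\psi$ of $X$ is Lipschitz. The potential $U$ in (2.2) is smooth and nonzero on $\mathcal U$, and zero elsewhere.

**Step 1: The ansatz.** Parametrize the components of $\mathcal U$ by $[0,1]^2$ or $\mathbb R/\mathbb Z\times[0,1]$. Divide them into squares $Q_j$ of side $d$, with centres $p_j$. Let $w=w_j$ be a conformal coordinate centred at $p_j$, obtained by translation from a fixed finite atlas. Put $\alpha_j=\int_{Q_j}U$. Then
$$|\alpha_j|\asymp d^2,\qquad\int_{Q_j}Uw=O(d^4).$$
Fix $\kappa>0$ such that $\{|w_j|\le2\kappa d\}\subset Q_j$.

By tangency, we can choose the planar coordinate $u$ on $G_{p_j}$ so that the point of contact is $u=0$ and the spinor is $i\Psi_j^0$, with $\Psi^0_j(0)=J\psi(p_j)$. Lemma 2.2 provides three holomorphic sections $\mathbf e_j$, vanishing at $0$, such that the real period of $\Psi_j^0+t\cdot\mathbf e_j$ is $t+O(|t|^2)$ for $t\in\mathbb R^3$. By compactness the bounds are uniform in $j$.

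The unknowns are a section $e$ of $\mathcal E(-E)$, vectors $y_j\in\mathbb C^2$ real-orthogonal to $J\psi(p_j)$, and vectors $t_j\in\mathbb R^3$. They range over
$$\|e\|_{C^{1/2}}\le C_2d,\qquad|y_j|,|t_j|\le C_1d.\tag{4.1}$$
Put $b_j=J(\psi+e)(p_j)+y_j$. Let $\Psi_j=R_j(\Psi_j^0+t_j\cdot\mathbf e_j)$, where $R_j\in\mathbb R_+SU(2)$ is determined by $\Psi_j(0)=b_j$. Define
$$\Pi_j(w)=\frac{\alpha_j}{w}\Psi_j\Big(\frac{\alpha_j^2}{w}\Big),\qquad F_j(w)=\Pi_j(w)-\int_{Q_j}\frac{U(w')\,b_j}{w-w'}\,dA(w'),$$
$$\tilde\psi=\psi+e+\sum_j\chi_1(w_j)F_j .$$
Here $\chi_1$ is a cutoff of fixed small radius.

The domain of $\tilde\psi$ is $S$ minus those points near $p_j$ at which $u=\alpha_j^2/w$ lies outside the domain of $G_{p_j}$. Thus we have inserted a copy of $G_{p_j}$, joined to $S$ by the neck $uw=\alpha_j^2$. Let $c_j=\{|w|=|\alpha_j|\}$, and let $A_j$ be the part where $|w|\le|\alpha_j|$.

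In Steps 1 and 2, for $d$ small, the constants in $O(\cdot)$ do not depend on $C_1$ and $C_2$.

The terms of order $1/w$ in $F_j$ cancel, and the first moment is $O(d^4)$. So $|F_j|\le Cd^4/|w_j|^3$ for $|w_j|\ge\kappa d$. Summing over the grid gives
$$\sum_j|\chi_1F_j|=O(d)\quad\text{outside the discs }|w_j|\le\kappa d.\tag{4.2}$$
On the $j$-th disc write $\tilde\psi=g_j+\Pi_j$. Then $g_j=\psi+e+O(d)$, and $g_j$ is bounded in $C^{1/2}$.

**Step 2: Solving the equations.** By (2.2), $\tilde\psi$ is holomorphic if
$$\mathcal De=\pi U\Big(\sum_jb_j1_{Q_j}-J\psi-Je\Big)-\sum_jF_j\,\bar\partial\chi_1 .$$
The right side is bounded by $C(C_1+1)d+CC_2d^{3/2}$. There are three kinds of real periods.

- *On the spine of $S$.* By (4.2), the periods vanish if $\operatorname{Re}\oint_{C_m}\Phi(\psi,e)\,dw$ equals a quantity that is $O(d)$.
- *On $c_j$.* Here $\tilde\psi=g_j(0)+\alpha_jb_j/w+O(d)$. So the period vanishes if $\operatorname{Im}\Phi(g_j(0),b_j)$ equals a quantity that is $O(d)$. By (2.1), this can be written as $y_j=O(d)$.
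- *On the core of the $j$-th annulus.* In the coordinate $u$ the spinor is $i\big(\Psi_j(u)+\alpha_ju^{-1}g_j(\alpha_j^2/u)\big)$. So this period vanishes if $t_j$ equals a quantity that is $O(d)$.

All the right sides depend continuously on the unknowns. Solve the equation for $e$ and the first period conditions by the right inverse of Lemma 2.2, whose range lies in $W^{1,8}\subset C^{3/4}$. Choosing first $C_1$ and then $C_2$ large, we get a continuous compact map of the set (4.1) into itself.

Schauder's theorem gives a fixed point. For it, $\tilde\psi$ is holomorphic and has no real periods. Let $\tilde X=2\operatorname{Re}\int\Phi(\tilde\psi)\,dw$, normalized to agree with $X$ at a point of each component.

**Step 3: The shape of the surface.** Put $a=\psi(p_j)$. The spinor of $\tilde X$ is:

- $\psi+O(d)$ outside the discs;
- $a+\alpha_jJa/w+O(d)$ for $|\alpha_j|/2\le|w|\le\kappa d$;
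- $i\big(\Psi^0_j(u)+\alpha_ja/u\big)+O(d)$ in the coordinate $u$, for $|u|\ge|\alpha_j|/2$.

It has no zeros, because $a\perp Ja$. The section $a+\alpha_jJa/w$ is the spinor of a catenoid with waist $c_j$. So at scale $|\alpha_j|$ the necks converge smoothly to catenoids.

Outside the regions $|w|\le R|\alpha_j|$ of $S_0$, we have $d\tilde X-dX=O(d+1/R)$. Outside the region $|u|\le R|\alpha_j|$ of $A_j$, the same holds with $G_{p_j}$ in place of $X$. These complements are uniformly quasiconvex, so for large $R$ the map $\tilde X$ is bi-Lipschitz on them wherever the model is an embedding. Together with the catenoid limits, this proves (1) and (2).

To prove (3), pick $o_j\in\tilde X(c_j)$. Put $n_j=n(p_j)$ and $\tau_j=2|\alpha_j||\psi(p_j)|^2\asymp d^2$. Integrating, and using (2.1) and (2.2), gives
$$\tilde X=o_j+X-X(p_j)-\tau_jn_j\log\frac{|w|}{|\alpha_j|}+O(d^2),\qquad|\alpha_j|\le|w|\le\kappa d,\tag{4.3}$$
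$$\tilde X=o_j+G_{p_j}(u)-X(p_j)+\tau_jn_j\log\frac{|u|}{|\alpha_j|}+O(d^2+d|u|)\quad\text{on }A_j.\tag{4.4}$$

Suppose that (3) fails along a sequence $d\to0$, at a point $u\in A_j$. Put $\varrho=\operatorname{dist}(p_i,p_j)\ge cd$. By (1) and (G), we have $\varrho\to0$ and $u\to0$.

Apply (4.3) at $|w|=\kappa d$ for both $i$ and $j$. Between the two discs use $d\tilde X-dX=O(d)$, and note that $\tau_in_i-\tau_jn_j=O(d^2\varrho)$. This gives
$$o_i-o_j=X(p_i)-X(p_j)+O(d\varrho).$$
By (4.4), it follows that
$$G_{p_j}(u)+\tau_jn_j\log\frac{|u|}{|\alpha_j|}=X(p_i)+O(d\varrho+d|u|).$$
In particular $|u|\asymp\varrho$. Applying $\delta_{p_j}$ and using (G), we obtain
$$c\,d^2\log(1/d)+c\varrho^2\le Cd\varrho .$$
This is impossible for small $d$. ∎

## 5. Cutting an embedded surface along a minimal disc

Let $V\subset\mathbb R^3$ be a bounded open set. Let $\rho:V\to\mathbb R$ be smooth without critical points, and let $\ell>0$.

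Call a piece *adapted* if its boundary lies in $\{\rho>\ell\}$, and the part of its image in $\{\rho\ge\ell\}$ is a compact subset of $\{\rho<2\ell\}$. By *trimming* we mean discarding the part above a regular level of $\rho$ slightly larger than $\ell$.

Fix an embedded piece $X:K\to\mathbb R^3$ whose image avoids $\{\rho\ge\ell\}$. Call a compact set $Y\subset\mathbb R^3$ *attainable* if for every $\eta>0$ there is an embedded adapted piece $X':M'\to\mathbb R^3$ such that:

- $K\subset\mathring M'$, and $X'$ is $\eta$-close to $X$ on $K$;
- $X'(M'\setminus K)$ lies within distance $\eta$ of $Y$.

Attainability persists under limits in $X|_K$ and in $Y$.

**Lemma 5.1.** *Let $X:M\to\mathbb R^3$ be an adapted piece with $M=M_0\cup M_1\cup\dots\cup M_N$. Suppose that $M_1,\dots,M_N$ are pairwise disjoint orientable domains without ends, and that each meets $M_0$ along a union of curves $c_k$. Assume that:*

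- *$X$ embeds each of $M_0,\dots,M_N$;*
- *no double point of $X|_{M_0\cup\dots\cup M_k}$ lies on $c_k$;*
- *$K\subset\mathring M_0$ contains all the ends and no double point of $X$.*

*Then the closure of $X(M\setminus K)$ is attainable.*

*Proof.* Use Lemma 2.1 and trim at a generic level. The double set of $X|_{M_0\cup M_1}$ then consists of finitely many disjoint transverse curves. They are closed or end on the boundary of both sheets, and they avoid $K$ and all the $c_k$.

The sheet in $M_1$ is two-sided along each curve. So is the other sheet, because the normal bundle of a curve in ℝ³ is orientable.

Apply Theorem 3.1 to these curves one after another, trimming slightly each time. By transversality, the remaining curves persist and no new ones appear in $M_0\cup M_1$. We obtain an embedded surface that replaces $M_0\cup M_1$.

The changes are $C^1$-small near $K$ and the curves $c_k$, and small in Hausdorff distance elsewhere. So the hypotheses persist for $k\ge2$, and induction on $N$ finishes the proof. ∎

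Let $P\subset V$ be a minimal graph of slope at most $1/2$ over a closed disc in some plane. Assume that $\rho|_P$ has a single critical point, a nondegenerate minimum with value less than $\ell$, and that $\rho>2\ell$ on $bP$. Assume that $P$ and the level set $\{\rho=2\ell\}$ bound an open *lens* $\Lambda\subset\{\rho<2\ell\}$. We say that $\Lambda$ lies *above* $P$, and write $h$ for the height above the graph.

**Proposition 5.2.** *If $Y$ is attainable and $X(K)\cap\overline\Lambda=\varnothing$, then $(Y\setminus\Lambda)\cup P$ is attainable.*

*Proof.* Let $\Sigma$ be the image of an embedded adapted piece as in the definition of attainability for $Y$. After trimming, and translating $P$ slightly, $\Gamma=\Sigma\cap P$ is a transverse intersection. It consists of disjoint closed curves and arcs in a disc $P_1=P\cap\{\rho\le\ell_1\}$, where $\ell_1>\ell$, and the arcs end on $bP_1$. Discard $\Sigma\cap\Lambda$, and call the rest $\Sigma^-$.

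**Caps.** Each component $\Gamma_k$ of $\Gamma$ cuts off a disc or annulus in $P_1$ that reaches $bP_1$. For a closed curve we take its exterior. Round the corners of this region above the level $\ell$.

By the implicit function theorem, there is a minimal graph over this region with small nonnegative boundary height, zero along $\Gamma_k$ but not identically zero. By the maximum principle and Hopf's lemma, this *cap* lies above $P$ and leaves $\Gamma_k$ with a small positive slope.

Attach each cap to $\Sigma^-$. Different caps may cross, but after trimming each one meets $P$ only in its own curve.

The corner along $\Gamma_k$ has angle less than $\pi$. Its outer unit normals form an arc in the normal plane of $\Gamma_k$. Because the cap rises, each of these normals has a nonzero component tangent to $P$.

**Annuli.** Let $q\in\Gamma$. Parametrize $P$ conformally by a planar domain with $q$ at $w=0$, and let $\psi=\sum\psi_kw^k$ be its spinor near $0$. For small $\beta>0$ put
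$$\psi_\beta(w)=\psi(w)+\frac\beta w\,J\psi(\beta^2/\bar w).$$
This is holomorphic on an annulus. The residue of $\Phi(\psi_\beta)$ is $2\beta\sum_k\beta^{2k}\Phi(\psi_k,J\psi_k)$, which is real by (2.1). So $\psi_\beta$ defines a minimal annulus $G_{q,\beta}$, which we centre at $q$.

At scale $\beta$ this annulus converges to a catenoid with axis normal to $P$. For $|w|\ge\beta$, up to an error $O(\beta)$, it is $P$ displaced by $2\beta|\psi_0|^2\nu(\psi_0)\log(|w|/\beta)$. The substitution $w\mapsto\beta^2/\bar w$ describes the other half in the same way, with the opposite sign.

Shrink $P$ slightly. Then $G_{q,\beta}$ is embedded, and $|h|\ge c\beta\log(|w|/\beta)-C\beta$ on each half.

Let $n$ be one of the outer normals at $q$. The limit catenoid has exactly one point at which $n$ is normal and points into the region containing the axis. Its Gauss map is a local diffeomorphism. So $G_{q,\beta}$ has a nearby point with normal $n$, depending continuously on $q$ and $n$.

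Translate $G_{q,\beta}$ by $O(\beta)$ to move this point to $q$. The translate meets $P$ only within $O(\beta)$ of $q$. At scale $\beta$, the curve $\Gamma$ converges to the tangent line of a parallel circle of the catenoid.

Hence, for small $\beta$, the translate meets $\Gamma$ only at $q$. Moreover, the signed distance to it, restricted to $\Gamma$, has a nondegenerate maximum at $q$. This holds uniformly in $q$ and $n$. Fix such a $\beta$.

**Rounding the corners.** Roll a ball of radius $r\ll\beta$ inside each corner. This replaces the corners by strips $\mathcal U$ of tubes of radius $r$. The centre curves of the tubes converge smoothly to $\Gamma$ as $r\to0$.

Truncate the resulting surface above the level $\ell$, so that the strips are annuli or rectangles. We get a surface $S$ as in Section 4. It has a spine avoiding $\mathcal U$, because each cap is a disc or annulus attached along one curve.

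For $p\in\mathcal U$, let $q$ be the nearest point of $\Gamma$. Let $G_p$ be the translate of $G_{q,\beta}$, chosen as above, that is tangent to the strip at $p$. We verify (G) for small $r$.

On the centre curve, $\delta_p$ has a critical point with value $-r$. By the preceding discussion, this is a nondegenerate maximum and the only maximum near $q$. Away from $q$, the strips stay at a positive distance from $G_p$.

Since $\delta_p$ is 1-Lipschitz, $\delta_p\le0$ on the tube, with equality only at $p$. The Hessian of $\delta_p$ on the tube at $p$ is negative definite. Indeed, its entries are at most $-c$ along the tube, $-1/r+O(1)$ across it, and $O(1)$ off the diagonal. This proves (G).

**Conclusion.** Apply Proposition 4.1 and trim. Let $M_0$ consist of $\Sigma^-$, the strips, the half necks in $S_0$, and thin collars of the caps. List the remaining parts of the caps first, and the surfaces $A_j$ after them.

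Each of these domains is embedded. No cap passes through a strip, or through the attaching curve of another cap. By Proposition 4.1, no neck curve $c_j$ contains a double point. So Lemma 5.1 applies.

All the added material lies as close to $P$ as we please. To achieve this, choose the height of the caps, then $\beta$, then $r$, then $d$ small enough. The proposition follows. ∎

## 6. Long collars and the proofs of the main theorems

**Theorem 6.1.** *Let $X:K\to\mathbb R^3$ be an embedded piece, and let $\delta,R>0$. There is an embedded piece $X':K'\to\mathbb R^3$, with $K\subset\mathring K'$, that is arbitrarily close to $X$ on $K$ and has the following property.*

*The set $K'\setminus\mathring K$ has one component for each boundary curve $\Gamma$ of $K$. This component is orientable, has exactly two boundary curves, and is mapped into the $\delta$-neighbourhood of $X(\Gamma)$. The distance between its two boundary curves is greater than $R$.*

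*Proof.* We work in disjoint thin tubes around all the boundary curves at once, and describe one of them. Extend $X$ slightly. Near $X(\Gamma)$ there are coordinates $(\sigma,y_1,y_2)\in\Gamma\times\mathbb R^2$ in which the extended surface is $\{y_2=0\}$ and $X(K)$ is $\{y_2=0,\ y_1\le0\}$. We can choose them so that the metric on the $y$-planes is Euclidean up to $O(|y|)$.

**The double spiral.** Let $c(\phi)$, $\phi\in\mathbb R$, be a unit speed plane curve, symmetric in the $y_1$-axis. Let $c(0)=0$ and $c'(0)=(0,1)$, and let the curve bend towards $y_1<0$. Choose its curvature positive and strictly increasing in $|\phi|$. Make the curvature grow so fast that an osculating circle lies in $\{y_2>0\}$ before the curve has turned through $\pi/2$.

By the Tait–Kneser theorem, the osculating discs of each half of the curve are nested. So $c$ is embedded and bounded, and it meets the $y_1$-axis only at $0$.

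Scale $c$ down so that it lies in a tiny disc and has large curvature everywhere. Put $\phi_0=4R+4$. Then
$$\mathcal W=\Gamma\times c\big([-\phi_0-3,\phi_0+3]\big)$$
is an embedded, strictly mean convex annulus in the $\delta$-tube. It meets the extended surface only along $X(\Gamma)$, and transversely.

Let $V$ be a thin tubular neighbourhood of the interior of $\mathcal W$. Let $\rho$ be the signed distance to $\mathcal W$, positive on the convex side. Extend $\phi$ to $V$ by nearest point projection. For $V$ thin, the levels of $\rho$ are strictly mean convex, $|\nabla\phi|\le2$, and $\rho\le0$ on $X(K)\cap V$.

**The discs.** For $q\in V$ with $|\phi(q)|\le\phi_0$, let $P_q$ be a small minimal disc tangent at $q$ to the level surface of $\rho$. Choose it so that its second fundamental form at $q$ is the trace-free part of that of the level surface. Pieces of planes and scaled Enneper surfaces will do.

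By strict mean convexity, the Hessian of $\rho|_{P_q}$ at $q$ is positive definite. So, for discs of a uniform small radius, $\rho|_{P_q}$ is strictly convex with minimum at $q$, and
$$|\nabla^{P_q}\rho|^2\le C\big(\rho-\rho(q)\big).\tag{6.1}$$
Fix $\ell>0$ so small that, whenever $0<\rho(q)<\ell$, the disc $P_q$ satisfies the hypotheses of Proposition 5.2 and lies in $\{|\phi|<\phi_0+1\}$. Its lens $\Lambda_q$ misses $X(K)$. It contains the normal segment above $q$ up to the level $2\ell$.

**The layers.** The extension of $X$ up to the level $3\ell/2$ is an embedded adapted piece. So the added annulus is attainable.

Let $a=\ell/(n+1)$, where $n$ is large. For $j=1,\dots,n$ in turn, choose finitely many points $q$ on the level $\rho=ja$ whose lenses cover
$$\{|\phi|\le\phi_0,\ (j+\tfrac12)a\le\rho\le\ell\}.$$
Apply Proposition 5.2 to the corresponding discs, one at a time.

Each generation of lenses removes all earlier material in the region it covers, and later discs lie higher. So the final attainable set $Y$ has the following property. In the layer
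$$\{|\phi|\le\phi_0,\ (j+\tfrac12)a\le\rho<(j+1)a\},$$
it is contained in the finitely many discs of generation $j$.

Consider a rectifiable path in $Y$ from $X(\Gamma)$ to $\{\rho\ge\ell\}$. If it reaches $|\phi|=\phi_0$, its length is at least $2R$. Otherwise it crosses all $n$ layers. In each layer its velocity is almost everywhere tangent to one of the discs. By (6.1), its length is then at least
$$n\cdot\frac{a/2}{\sqrt{Ca}}\ge c\sqrt{n\ell}.$$
For large $n$ this is at least $2R$.

Now take embedded pieces that realize the attainability of $Y$ with $\eta\to0$. Eventually the distance from $\Gamma$ to their boundary exceeds $3R/2$. Otherwise the Arzelà–Ascoli theorem would give a path in $Y$ of length at most $3R/2$. Fix such a piece, trim it, and discard the components that do not meet $K$.

**Topology.** Let $A$ be the part attached along $\Gamma$. It has further boundary curves, because $\rho$ cannot have an interior maximum on a minimal surface when its levels are strictly mean convex.

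Together with a collar of $\Gamma$ in $K$, the surface $A$ is properly embedded in a solid torus $\{|\phi|\le\phi_0+2,\ -\ell\le\rho\le\ell'\}$. It misses the face $\phi=\phi_0+2$, which carries the first homology of this solid torus. Hence $A$ has even intersection number with every closed curve there. So it is two-sided, and therefore orientable.

Finally, join the outer boundary curves of $A$ into a single curve by bands compatible with the orientation. For their core arcs, take paths in $A$ pushed slightly off the surface. Lemma 2.3 makes the result an embedded piece. The bands are attached at the far boundary, so they create no shortcuts. ∎

### Proof of Theorems 1.1 and 1.3

For Theorem 1.1 put $E=\varnothing$. If no $K$ is given, let $K$ be a disc avoiding $E$, and let $X_0$ be a flat embedding.

Choose an exhaustion $K=M_0\Subset M_1\Subset\cdots$ of $M$ by compact connected smooth domains whose boundaries avoid $E$. Arrange that every component of $M\setminus\mathring M_j$ is noncompact and has connected boundary. Then each component of $M_{j+1}\setminus\mathring M_j$ has exactly one boundary curve in $bM_j$, and at least one in $bM_{j+1}$. It is obtained from a collar of the former curve by attaching finitely many bands, and one disc, joined by a band, for each of its points of $E$.

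We construct embedded pieces $X_j:K_j\to\mathbb R^3$, with $K_0=K$ and $K_j\subset\mathring K_{j+1}$. The surface $K_j$ will be $M_j$ with finitely many tori added by connected sum outside $K$.

Given $X_j$, apply Theorem 6.1 with $R=2$ and a small number $\delta_j$. This attaches to each boundary curve an annulus with some handles. Then use Lemma 2.3 to attach, at its outer boundary, the bands required by $M_{j+1}$, twisted or not as required.

For each new point of $E$, first add as a separate component the exterior of a huge disc in a horizontal plane at a new height. This is a disc with one planar end, and it is disjoint from the current surface. Then join it to the surface by a band. The connecting arc exists because the complement of an embedded piece is connected: a crossing can be rerouted along the surface and around its boundary.

This defines $X_{j+1}$, as close to $X_j$ on $K_j$ as we wish.

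Choose the approximations to improve fast enough. Then $X_j$ converges on $M^*=\bigcup_jK_j$ to a map $X$ that restricts to an embedded piece on each $K_j$. We can also keep the width of every collar from Theorem 6.1 greater than $1$.

So $X$ is an injective minimal immersion with a horizontal planar end at each point of $E$. A divergent path either runs into one of these ends or crosses infinitely many collars. Hence $X$ is complete.

The surface $M^*$ is obtained from $M$ by a locally finite family of connected sums with tori. By the Kerékjártó–Richards theorem [21], an open surface is determined by its genus, its orientability class, and its space of ends with the subsets of nonplanar and non-orientable ends. Since all ends of $M$ already have infinite genus, none of these invariants changes. Thus $M^*\setminus E$ is diffeomorphic to $M\setminus E$, which proves Theorem 1.3.

When $E=\varnothing$, apply the same classification to each component of $M\setminus K$ with a disc glued in. This gives a diffeomorphism $M^*\to M$ that is the identity on $K$.

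It remains to control the limit set when $E=\varnothing$. Let $U_j$ be the open $\delta_j$-neighbourhood of $X_j(bK_j)$. All bands can be placed close to the new collars, so $X_{j+1}$ maps $K_{j+1}\setminus\mathring K_j$ into $U_j$. Choose $\delta_0<\delta$, and $\delta_j<1/j$ for $j\ge1$, so small that:

- $\overline U_j$ consists of disjoint tubes, one for each boundary curve;
- $\overline U_j\subset U_{j-1}$, and $\overline U_j\cap X_j(K_{j-1})=\varnothing$;
- $\overline U_j$ is covered by $\delta_j^{-1-1/j}$ balls of radius $2\delta_j$.

For sufficiently close later approximations, the limit satisfies
$$X(M^*\setminus K_j)\subset U_j,\qquad X(K_{j-1})\cap\overline U_j=\varnothing .$$
So $X$ is bounded, and $X(M\setminus K)\subset U_0$. The limit set $Z$ lies in $\bigcap_j\overline U_j$. Therefore $Z$ misses the image of $X$ and has Hausdorff dimension at most one.

Distinct ends eventually lie in distinct tubes, so their limit sets are disjoint. Finally, a compact set of dimension at most one does not separate a ball in ℝ³. Hence $B\setminus Z$ is a domain, and $X$ is proper in it. ∎
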